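\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{Examples of closed manifolds with positive Ricci curvature from arbitrary surgeries in the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be obtained from $S^n$ ($n\ge8$) by any sequence of surgeries on spheres of dimension between $1$ and $\frac n2-2$. We prove that $M$ admits positive Ricci curvature if it is not spin or if $b_2(M)>0$. The spheres and their framings are arbitrary. The result extends to boundaries of handlebodies, orientable or not, whose fundamental group is that of an $(n-2)$-dimensional spherical space form. We also give a negative answer to a question of W.-Q. Li on the Bakry--\'Emery dimension of Hitchin spheres.
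\end{abstract}

\section{Introduction}

Gromov--Lawson \cite{GL} and Schoen--Yau \cite{ScY} showed that positive scalar curvature survives every surgery of codimension at least three. This led to the classification of the simply connected manifolds of positive scalar curvature in dimensions at least five \cite{GL,St}. The corresponding problem for Ricci curvature is open: {\it which sequences of surgeries on the sphere produce a manifold of positive Ricci curvature?}

The first answers came from Sha and Yang \cite{SY}, who treated small round spheres with large product neighbourhoods. Wraith \cite{Wr} allowed other framings, and Reiser \cite{R1} allowed more general pieces to be glued in. These theorems apply to many tree-like plumbings and highly connected manifolds \cite{CW}. Perelman \cite{P} and Burdick \cite{Bu} developed a parallel theory for connected sums. In all of this work the surgery sphere has to lie in a special geometric position, which a sphere running over earlier handles usually does not.

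In roughly half of the range of dimensions we replace these geometric hypotheses by one condition on $\pi_2$.

\begin{theorem}\label{main}
Let $n\ge8$ and let $W$ be a compact connected $(n+1)$-manifold built from handles of index at most $\frac n2-1$. Let $F\colon W\to X_0$ be a $2$-connected map to a closed $(n-2)$-manifold of positive Ricci curvature. Suppose that $w_2(W)$, or some class in $H^2(W;\Z)$, is odd on an element of $\ker(\pi_2W\to\pi_2X_0)$. Then $\partial W$ admits a metric of positive Ricci curvature.
\end{theorem}

Taking $X_0=S^{n-2}$ and for $W$ the trace of the surgeries, capped off by a disc, we get

\begin{corollary}\label{cor1}
Let $M$ be obtained from $S^n$, $n\ge 8$, by successive surgeries on spheres of dimension between $1$ and $\frac n2-2$. If $M$ is not spin, or if $b_2(M)>0$, then $M$ admits positive Ricci curvature. In every case $M\#(S^2\times S^{n-2})$ does.
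\end{corollary}

Taking a space form for $X_0$, we get

\begin{corollary}\label{cor2}
Let $W^{n+1}$, $n\ge8$, be compact, connected and built from handles of index at most $\frac n2-1$. Suppose that $\pi_1W$ acts freely and orthogonally on $S^{n-2}$; for example, it has order two, or it is finite cyclic and $n$ is odd. If the universal cover of $W$ is not spin, then $\partial W$ admits positive Ricci curvature. In every case $\partial W\#(S^2\times S^{n-2})$ does.
\end{corollary}

These results do not settle the whole surgery problem. They say nothing about handles of index above $\frac n2-1$, and for spin manifolds with $b_2=0$ Corollary \ref{cor1} needs the extra summand.

The proof uses the Bakry--\'Emery tensor $\Ric+\Hess f-\frac1q\,df\otimes df$ with $q=2$. For a closed manifold $M$, let $q_{\rm BE}(M)$ be the infimum of the $q>0$ for which this tensor can be made positive. Let $\Sigma$ be a Hitchin sphere, that is, a homotopy sphere with nonzero $\alpha$-invariant. Reiser and Tripaldi \cite{RT} showed that $q_{\rm BE}(\Sigma)\ge4$. Li \cite{L} proved that $q_{\rm BE}(\Sigma)$ is finite and asked whether it equals $4$. An elementary computation, given in Appendix \ref{appB}, shows that it never does.

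\begin{proposition}\label{li}
If a closed manifold $M^n$, $n\ge3$, has no metric of positive scalar curvature, then $q_{\rm BE}(M)\ge\frac{4(n-1)}{n-2}$. In particular $q_{\rm BE}(\Sigma)>4$ for every Hitchin sphere.
\end{proposition}

The main difficulty in Theorem \ref{main} is to realize the tangent bundle of $W$ on a positively curved weighted manifold of dimension only $n-2$. We do so by blowing up an {\it immersed} submanifold of codimension four. That such blow-ups give enough bundles is a variant of theorems of Segal \cite{Se} and Becker \cite{Be}. The idea of paying for a blow-up with a small warped $2$-sphere is due to Hupp, Naber and Wang \cite{HNW}, who blew up points; see also Zhou \cite{Zh}. Our way of deleting handles is a parametrized form of the surgery in \cite{SY}.

We use two known facts about manifolds with boundary.
\vspace{0.2cm}

\noindent{\bf Gluing} (Perelman \cite{P}). {\it Suppose that two manifolds of positive Ricci curvature are glued by an isometry of compact boundary components, and that the sum of the two outward second fundamental forms is positive definite. Then the metric can be smoothed near the seam with positive Ricci curvature.}
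\vspace{0.2cm}

\noindent{\bf Cores} (\cite{P}; \cite{Bu,R2}). {\it The complement of an open ball in $\mathbb{CP}^2$, or in $S^j\times S^j$ with $j\ge3$, has a metric of positive Ricci curvature with round, strictly convex boundary.}
\vspace{0.2cm}

Let $H\subset SO(4)$ be the group generated by $U(2)$ and complex conjugation. Perelman's metric on the punctured $\mathbb{CP}^2$ is a family of Berger spheres, so it is $H$-invariant. His smoothing preserves this symmetry.

\section{The construction of the metrics}

Put
\[a=n-2\ge6,\qquad j=\lfloor a/2\rfloor\ge3,\qquad \gamma=\frac2{a(a-2)}.\]
For a function $f$ and $h=e^{-f/2}$, write
\[\Ric_f=\Ric+\Hess f-\tfrac12\,df\otimes df=\Ric-2\,\frac{\Hess h}{h}.\]
Call a compact $a$-manifold {\it good} if it carries a pair $(g,f)$ with $\Ric_f>0$ and strictly convex (possibly empty) boundary. There is no boundary condition on $f$. The proof has four steps.
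\begin{enumerate}[(1)]
\item Blow-ups $X'$ of $X_0$ along immersed submanifolds of codimension four are good (\S\ref{s1}, \S\ref{s2}).
\item Deleting a handle of index at least three from a good manifold leaves a good manifold (\S\ref{s3}).
\item The boundary of a $3$-disc bundle over a good manifold has positive Ricci curvature (\S\ref{s4}).
\item $W$ is a $3$-disc bundle over a manifold obtained from such an $X'$ by deleting such handles (\S\ref{s5}, \S\ref{s6}).
\end{enumerate}

If $\tilde g=e^{2\varphi}g$ and $\tilde f=f+(a-2)\varphi$, the conformal change formulas give
\begin{equation}\label{conf}
\widetilde{\Ric}_{\tilde f}=\Ric_f-\bigl(\Delta\varphi-\langle df,d\varphi\rangle\bigr)g-\tfrac a2\,(df\otimes d\varphi+d\varphi\otimes df)-\gamma^{-1}d\varphi\otimes d\varphi .
\end{equation}
For $\varphi=\gamma\log u$ we have $\Delta\varphi=\gamma\Delta u/u-\gamma^{-1}|d\varphi|^2$, and hence
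\begin{equation}\label{conf2}
\widetilde{\Ric}_{\tilde f}\ \ge\ \Ric_f-\gamma\,\frac{\Delta u+(a+1)|df|\,|du|}{u}\,g .
\end{equation}
Taking $f=0$, we see that a closed $a$-manifold is good if it has a metric and a positive function $u$ with
\begin{equation}\label{S}
\Ric>\gamma\,\frac{\Delta u}{u}\,g .
\end{equation}

\subsection{The construction of the local models}\label{s1}

We begin by opening a sharp cone slowly into a Euclidean one. Let $g_S$ be the unit round metric on $S^{k-1}$.

\begin{lemma}\label{cone}
Let $k\ge3$ and $0<\theta_0<1$. There are $R>3$ and a smooth positive function $\theta(r)$, equal to $\theta_0$ on $(0,3]$ and to $1$ on $[R,\infty)$, such that
\[G=dr^2+\theta(r)^2r^2g_S,\qquad u=1+(R/r)^{1/2}\]
satisfy $\Delta u<0$ and \eqref{S}.
\end{lemma}

\begin{proof}
Fix a nondecreasing function $\vartheta$ equal to $\theta_0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. For large $L$ put $\theta(r)=\vartheta(L^{-1}\log r)$, $R=e^L$ and $C=\theta r$. Then $C'=\theta+O(L^{-1})$ and $rC''=O(L^{-1})$. The eigenvalues of $\Ric$ are
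\[-(k-1)\frac{C''}{C},\qquad -\frac{C''}{C}+(k-2)\frac{1-C'^2}{C^2},\]
so $\Ric\ge-O(L^{-1})r^{-2}$. Moreover
\[\Delta u=\bigl(k-\tfrac52+O(L^{-1})\bigr)\frac{u'}r\le\frac{u'}{4r}<0 .\]
For $r\le R$ we have $-u'/u\ge1/(4r)$, so $\Delta u/u\le-1/(16r^2)$. For $r\ge R$ the metric is flat.
\end{proof}

Let $Y$ be the blow-up of $\C^2$ at the origin, with $k=4$, or $\R^{2j}\#(S^j\times S^j)$, with $k=2j$. Start from the corresponding core and attach an end $dt^2+C(t)^2g_S$. Choose $C$ concave, strictly concave near $t=0$, eventually linear, and with $C'$ positive and small. After Perelman's smoothing and a rescaling, we have a metric on $Y$ with $\Ric\ge0$ whose end is a cone $dr^2+\theta_0^2r^2g_S$, $r\ge1$. Replace this cone by the metric $G$ of Lemma \ref{cone}.

To extend $u$ inwards, solve $\Delta v=-1$ on the compact region bounded by $\{r=3\}$, with zero boundary values. For small $\epsilon$, the function $u(2)+\epsilon v$ is smaller than $u$ at $r=1$ and larger at $r=3$. A regularized minimum joins the two functions and is strictly superharmonic. Since $\Ric\ge0$ in this region, \eqref{S} holds there.
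\vspace{0.2cm}

\noindent{\bf Conclusion}\quad $Y$ has a metric $g_Y$ and a positive function $u_Y$ satisfying $\Delta u_Y<0$ and \eqref{S}. For $r\ge R$ the metric is Euclidean and $u_Y=1+(R/r)^{1/2}$. For the blow-up of $\C^2$, both are $H$-invariant.

\subsection{Blowing up an immersed submanifold}\label{s2}

A {\it centre} in a manifold $X$ is a proper self-transverse immersion $Z\to X$ of codimension four, together with an $H$-structure on its normal bundle. The fibres of an $H$-bundle have a complex structure up to sign, so complex lines in them are well defined.

A tubular neighbourhood gives a local diffeomorphism $e\colon\mathcal U\to X$, an $H$-bundle $V\to\mathcal U$, and a section $\sigma$ vanishing transversally along $Z$. Let $X_l$ be the set of points with exactly $l$ preimages in $Z$. Near such a point the $l$ branches $\sigma_1,\dots,\sigma_l$ of $\sigma$ are part of a chart with values in $(\C^2)^l\times\R^{\dim X-4l}$. Replacing each factor $\C^2$ by its blow-up $Y$ defines a manifold $X'$ and a proper map
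\[\pi\colon X'\longrightarrow X .\]
The stratum $X_l$ has codimension $4l$. Its preimage $X'_l$ has codimension $2l$ and fibres over $X_l$ with fibre $(\mathbb{CP}^1)^l$. By Ehresmann's theorem, the diffeomorphism type of $X'$ does not change under deformations of the data that preserve transversality.

\begin{proposition}\label{blow}
If the closed manifold $X^a$ carries a solution $(g,u_0)$ of \eqref{S}, then so does its blow-up along any centre. If $a=2j$, so does $X\#(S^j\times S^j)$.
\end{proposition}

\begin{proof}
We treat the blow-up. The connected sum is the same argument with a single point as centre and the other model $Y$.

{\it Angles.} Given $\delta>0$, we may assume after an isotopy that at each multiple point the normal spaces of the branches are orthogonal up to an error $\delta$. Argue by descending induction on $l$. Along $X_l$, the normal space of $X_l$ is the direct sum of the normal spaces of the $l$ branches. Polar decomposition gives a canonical path of linear automorphisms making these summands orthogonal, and the path is short where they are already almost orthogonal. By induction this is the case near the deeper strata. Cut off the path there and realize it by an isotopy supported near a compact part of $X_l$. There are finitely many steps, so the final error can be made as small as we like.

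We may also assume that the $H$-structure is orthogonal for $g$ and that $e$ is the normal exponential map. Put $r=|\sigma|$ and fix an $H$-connection on the normal bundle.

{\it The metric.} Let $g_{Y,\epsilon}$ and $u_{Y,\epsilon}$ be the model scaled by $\epsilon$, so that $g_{Y,\epsilon}$ is Euclidean for $r\ge R\epsilon$. On the blow-up of $\mathcal U$, let $b_\epsilon$ be the symmetric tensor that annihilates horizontal vectors and equals $g_{Y,\epsilon}-\pi^*g_{\rm Euc}$ on the fibres. Let $u_\epsilon=1+\chi(r)(u_{Y,\epsilon}-1)$, where $\chi$ is a fixed cutoff equal to $1$ near $Z$. On $X'$ define
\[g_\epsilon=\pi^*g+\sum_ib_{\epsilon,i},\qquad u=u_0\prod_iu_i ,\]
where $i$ runs over the branches of $e^{-1}$, and $b_{\epsilon,i}$, $u_i$, $r_i$ are the corresponding branches of $b_\epsilon$, $u_\epsilon$, $r$. The number of branches is bounded.

Suppose that $g_\epsilon$ is not positive definite, or that \eqref{S} fails, at points $x_\epsilon$ with $\epsilon\to0$. Pass to a subsequence along which each $r_i$ converges and each $r_i/\epsilon$ is bounded or tends to infinity. Let $I$ be the set of branches for which it is bounded.

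{\it Case $I=\emptyset$.} Here $g_\epsilon=g$ near $x_\epsilon$. If $r_i$ has a positive limit, then $u_i\to1$ in $C^2$. For distinct branches with $r_i,r_{i'}\to0$ we eventually have
\[\Delta u_i\le-\frac{|du_i|}{r_i},\qquad\frac{|du_i|}{u_i}\le\frac1{2r_i},\qquad|\langle dr_i,dr_{i'}\rangle|\le2\delta .\]
If $\delta$ is small, the negative terms $\Delta u_i/u_i$ therefore absorb all cross terms involving these branches. So $\Delta u/u\le\Delta u_0/u_0+o(1)$ at $x_\epsilon$, a contradiction.

{\it Case $I\ne\emptyset$.} Dilate the chart given by the $\sigma_i$, $i\in I$, by $\epsilon^{-1}$. The connection terms disappear in the limit, and so do the other branches. Thus $\epsilon^{-2}g_\epsilon$ and $u$ converge locally smoothly on $Y^I\times\R^{a-4|I|}$. The limit function is a constant multiple of $\prod_{i\in I}u_Y$. The limit tensor differs from the product metric by the pull-back under $\pi$ of a constant tensor of size $O(\delta)$.

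For the product metric, $\Delta u/u$ is the sum of the negative quantities $\Delta u_Y/u_Y$ of the factors, so \eqref{S} holds. On the set where some $r_i\le R$ it holds with a uniform margin, and all the data have bounded derivatives. So it persists there for small $\delta$. Where all $r_i>R$, the limit metric is flat and the three estimates of the first case give $\Delta u<0$. The limit is therefore a metric satisfying \eqref{S}, again a contradiction.
\end{proof}

\subsection{Deleting a handle}\label{s3}

\begin{proposition}\label{del}
Let $B$ be good, and let $D\subset B$ be a neatly embedded disc, or an interior point, of codimension $k\ge3$. Then the complement of a tubular neighbourhood of $D$, with corners rounded, is good.
\end{proposition}

\subsubsection{The model}

Put $m=a-k$. Take the product of the metric $G$ of Lemma \ref{cone} with $\R^m$, where $\theta_0$ is still to be chosen. It satisfies \eqref{S} because $\Delta u<0$. So \eqref{conf2} gives a weighted metric with $\Ric_f>0$. Divide this metric by the constant $u(2)^{2\gamma}$ and write it as
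\[dt^2+C(t)^2g_S+A(t)^2g_{\R^m},\qquad h=h(t),\]
where $t=0$ at $r=2$ and $t$ increases as $r$ decreases. Here $A=(u/u(2))^\gamma$, so $A'>0$, and $C=\theta_0rA$. On $0\le t\le1$ we have $1\le r\le2$ and $C\le4\theta_0$. The first two derivatives of $\log A$, $\log C$ and $\log h$ are bounded there by a constant $\Lambda$ independent of $\theta_0$ and $R$. With $\Omega=h^2C^{k-1}A^m$, the eigenvalues of $\Ric_f$ are
\begin{align*}
\Ric_f(\partial_t)&=-(k-1)\frac{C''}C-m\frac{A''}A-2\frac{h''}h,\\
\Ric_f(\R^m)&=-(\log A)''-(\log\Omega)'(\log A)',\\
\Ric_f(S^{k-1})&=\frac{k-2}{C^2}-(\log C)''-(\log\Omega)'(\log C)'.
\end{align*}
Given $N$, choose $\ell\in(0,1]$ and a smooth function $\zeta$ on $(-\infty,\ell]$, zero for $t\le0$, with
\[\zeta'\ge0,\qquad\zeta''\ge N\zeta',\qquad\zeta'(\ell)=\Lambda+1 .\]
For example, $\zeta'$ can be a multiple of $e^{-1/t}$ on a short interval. Replace $C$ by $Ce^{\zeta}$ and $h$ by $he^{-k\zeta}$, and discard $\{t>\ell\}$.

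The first eigenvalue changes by $(k+1)\zeta''+O(\zeta')$, which is nonnegative if $N=N(k,\Lambda)$ is large. The second changes by $(k+1)\zeta'(\log A)'\ge0$. With $\zeta$ now fixed, the third is positive when $\theta_0$ is small. At $t=\ell$ both $A$ and $C$ have positive derivative, so this boundary is strictly convex. Finally, undo the constant rescaling.
\vspace{0.2cm}

\noindent{\bf Conclusion}\quad On $\R^m\times\{y\in\R^k:|y|\ge r_0\}$ there are a metric $\langle P\,\cdot,P\,\cdot\rangle$ and a weight $f_0(y)$ with positive weighted Ricci curvature and strictly convex boundary. The endomorphism $P(y)$ preserves $\R^k$ and is a positive scalar on $\R^m$. For $|y|\ge R$ we have $P=u^\gamma\,\mathrm{Id}$ and $f_0=(a-2)\gamma\log u$.

\subsubsection{Inserting the model}

Write $g=ds^2+g_s$ on a collar of $\partial B$, with $\partial_s$ pointing outwards. After an isotopy, $D$ is a product in a thin collar. Choose tubular coordinates $D\times\{|y|<r_1\}$ that are also a product there. Given $\delta>0$, we can arrange that $g$ is $\delta$-close to $g|_D+|dy|^2$ along $y=0$. To do so, make the two equal along $\partial D$, take the collar thin, and interpolate to an orthonormal normal frame on the rest of $D$.

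On $r_0\epsilon\le|y|\le R\epsilon$ define
\[g_\epsilon=g\bigl(P(y/\epsilon)\,\cdot,P(y/\epsilon)\,\cdot\bigr),\qquad f_\epsilon=f+f_0(y/\epsilon).\]
Outside this region, continue by the change \eqref{conf} with $\varphi=\gamma\log u_\epsilon$, where
\[u_\epsilon=1+\chi(|y|)\,(R\epsilon/|y|)^{1/2}\]
and $\chi$ is a fixed cutoff equal to $1$ near $0$.

In the first region, the limits of the rescaled data as $\epsilon\to0$ are $O(\delta)$-close in $C^2$ to the model, up to an additive constant in the weight. So for small $\delta$, and then small $\epsilon$, the weighted Ricci curvature is positive there and the new face is strictly convex. In the second region, $\Delta u_\epsilon\le-|du_\epsilon|/(4|y|)$ when $|y|$ is below a small constant $r_2$ independent of $\epsilon$. After decreasing $r_2$, \eqref{conf2} shows that $\Ric_f$ does not decrease there. For $|y|\ge r_2$ we have $u_\epsilon\to1$ in $C^2$.

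In the collar the new metric has the form $A^2ds^2+g_s(P\,\cdot,P\,\cdot)$, with $A$ and $P$ independent of $s$. The old face therefore has second fundamental form $\frac1{2A}(\partial_sg_s)(P\,\cdot,P\,\cdot)>0$. The two faces are transverse and have defining functions with positive definite Hessians. A regularized maximum of these functions rounds the corner and keeps the boundary strictly convex. This proves Proposition \ref{del}.\qed

\subsection{Closing up with a two-sphere}\label{s4}

\begin{proposition}\label{close}
Let $B$ be good with $\partial B\neq\emptyset$, and let $E\to B$ be a vector bundle of rank three. Then $\partial D(E)$ admits positive Ricci curvature.
\end{proposition}

\begin{proof}
Now let $s$ be the distance to $\partial B$. On a collar, $\Hess s\le-\lambda(g-ds^2)$ with $\lambda>0$. Choose a function $\beta(s)$ that is a positive multiple of $\sqrt s$ near $0$, is constant outside the collar, and satisfies $\beta'\ge0$ and $\beta''\le-N\beta'$. Then
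\[-\Hess\beta\ge\beta'\bigl(N\,ds^2+\lambda(g-ds^2)\bigr),\]
which dominates $(dh\otimes d\beta+d\beta\otimes dh)/h$ for large $N$. So $\rho=h\beta$ satisfies
\begin{equation}\label{rho}
\Ric-2\,\frac{\Hess\rho}\rho>0\quad\text{on }\operatorname{int}B .
\end{equation}
Near $\partial B$, the form $-\Hess\rho/\rho$ is positive and comparable to $s^{-2}ds^2+s^{-1}g$.

Give $E$ a connection metric with Euclidean fibres and let $M_\epsilon=\{v\in E:|v|=\epsilon\rho\}$. Since $\rho^2$ vanishes transversally on $\partial B$, this is a smooth closed hypersurface diffeomorphic to $\partial D(E)$. Its horizontal metric is $\hat g=g+\epsilon^2d\rho^2$. With $\omega=(1+\epsilon^2|d\rho|^2)^{-1/2}$, its second fundamental form has the eigenvalue $\mu=\omega/(\epsilon\rho)$ on the $2$-spheres and equals $-\omega\epsilon\Hess\rho$ horizontally. The curvature of $E$ contributes mixed terms of size $O(\epsilon^2\rho|d\rho|)=O(\epsilon^2)$.

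Near $\partial B$, $\omega^2$ is comparable to $s/(s+\epsilon^2)$ and $\hat g$ to $g+\epsilon^2s^{-1}ds^2$. Hence $|\mathrm{II}|=O(\epsilon^{-2})$, and
\[\mu^2\ge\frac c{s+\epsilon^2},\qquad\mu\cdot(-\omega\epsilon\Hess\rho)\ge\frac{c}{s+\epsilon^2}\,\hat g\]
for some $c>0$ independent of $\epsilon$. Both diagonal blocks of $\mathrm{II}$ are positive, and the ambient curvature is bounded. So the Gauss equation gives $\Ric\ge c/(s+\epsilon^2)-O(1)$. This is positive for $s\le s_0$ and small $\epsilon$, with $s_0>0$ independent of $\epsilon$.

Over the compact set $\{s\ge s_0\}$ we have a sphere bundle with shrinking round fibres. By O'Neill's formulas, the horizontal Ricci curvature tends to the tensor \eqref{rho}, the vertical Ricci curvature tends to $+\infty$, and the mixed terms stay bounded. So $\Ric>0$ there too.
\end{proof}

\subsection{The construction of the centre}\label{s5}

\begin{proposition}\label{centre}
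Let $K$ be a finite connected simplicial complex of dimension at most $j$, let $F\colon K\to X_0$ be a map to a closed connected $a$-manifold, and let $\eta$ be a stable vector bundle on $K$ with $w_1(\eta)=F^*w_1(X_0)$. Then there are a manifold $X$, equal to $X_0$ if $a$ is odd and to a connected sum of $X_0$ with copies of $S^j\times S^j$ if $a$ is even, a blow-up $X'$ of $X$, and a map $\kappa\colon K\to X'$ such that:
\begin{enumerate}[(i)]
\item $\kappa^*TX'$ is stably isomorphic to $\eta$;
\item $p\circ\kappa\simeq F$, where $p\colon X'\to X\to X_0$ is the natural map;
\item $p$ is an isomorphism on $\pi_1$, and its kernel on $\pi_2$ has order at most two.
\end{enumerate}
\end{proposition}

Say that a centre $Z$ {\it bounds} if $Z=\partial\widehat Z$ for a proper immersion $\widehat Z$ of codimension three, and the $H$-structure extends to the sum of the normal bundle of $\widehat Z$ and a trivial line. A {\it model} consists of a manifold $X$ of any dimension, a bounding centre in $X$, a map $X\to X_0$ along which $TX_0$ pulls back stably to $TX$, and a map $\kappa\colon K\to X'$ satisfying (i) and (ii). We construct a model, lower its dimension to $a$, and then transplant it into $X_0$.

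\subsubsection{A model of large dimension}

Embed $K$ in $X_0\times\R^{N_0}$ over a map homotopic to $F$, and let $Q$ be a regular neighbourhood. The class $\xi=\eta-TX_0\in\widetilde{KO}(Q)$ is orientable.

For a Euclidean plane bundle $\nu$, put $\C_\nu=\R\oplus\det\nu$. A local orientation of $\nu$ makes both $\nu$ and $\C_\nu$ complex lines, and reversing it conjugates both. So $\nu\oplus\C_\nu$ is an $H$-bundle. Evaluation at $z\in\nu$,
\[\Hom_\C(\nu,\C_\nu)\longrightarrow\C_\nu,\]
is an isomorphism for $z\ne0$. It therefore defines a class $\delta_0\in\widetilde{KO}(MO(2))$ on the universal Thom space. Its restriction to $BO(2)$ is $\nu-1-\det\nu$.

By Lemma \ref{SB} in Appendix \ref{appA}, $\xi$ is the pull-back of $\delta_0$ under a stable map $Q_+\to MO(2)$. Such stable maps are represented by self-transverse immersions $D\to Q$ of codimension two \cite{KS}. Let $\nu$ be the normal bundle of $D$, and $z$ the normal coordinate on a thin tubular neighbourhood. The Pontryagin--Thom map of a local diffeomorphism acts on compactly supported $KO$-theory by summing over branches. So $\xi$ is the sum, over the branches $i$ of this neighbourhood, of the difference classes
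\begin{equation}\label{diff}
\bigl[\Hom_\C(\nu_i,\C_{\nu_i})\xrightarrow{\ z_i\ }\C_{\nu_i}\bigr].
\end{equation}

Choose linear maps $w\colon\R^{N}\to\C_\nu$ depending smoothly on a point of $D$. For large $N$ and a generic choice, the maps belonging to the branches through any one point of $Q$ are jointly surjective. Put $X=\operatorname{int}Q\times\R^N$ and $\sigma=(z,w(v))$, $v\in\R^N$. This defines a centre. It bounds $\widehat Z=\{z=0,\ w(v)\in[0,\infty)\oplus0\}$.

The submanifold $\{v=0\}$ lifts to $X'$ by choosing the line $\nu_i\oplus0$ on each branch. Near this lift, $X'$ is described by the variables $v$ and $w_i'\in\Hom_\C(\nu_i,\C_{\nu_i})$, subject to $w_i(v)=w_i'(z_i)$. So the normal bundle of the lift is the kernel of the surjection
\[\R^N\oplus\bigoplus_i\Hom_\C(\nu_i,\C_{\nu_i})\longrightarrow\bigoplus_i\C_{\nu_i},\qquad(v,(w'_i))\longmapsto\bigl(w_i'(z_i)-w_i(v)\bigr).\]
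By \eqref{diff} its class is $N+\xi$. Restricting the lift to $K$ gives a model.

By Nash's theorem and Nash approximation \cite{BCR}, after shrinking $Q$ we may take $X_0$, $D$, $\nu$, $w$ and the tubular neighbourhood to be smooth and semialgebraic. Then so are $X'$ and $\pi$.

\subsubsection{Lowering the dimension}

Consider a semialgebraic model. Approximate $\kappa$ by a semialgebraic map in general position, so that $\dim\kappa^{-1}(X'_l)\le j-2l$ for all $l$. The compact semialgebraic set $\Gamma=\pi\kappa(K)$ then satisfies $\dim(\Gamma\cap X_l)\le j-2l$. The fibres of $\pi$ over $X_l$ have dimension $2l$, so
\begin{equation}\label{dim}
\dim\pi^{-1}(\Gamma)\le j .
\end{equation}
This estimate is the reason for using centres of codimension exactly four.

Let $\psi\ge0$ be a semialgebraic function of class $C^2$ with zero set $\Gamma$ \cite{DM}, considered on a small neighbourhood of $\Gamma$. It has finitely many critical values on each $X_l$ and on $\widehat Z$. Choose $\epsilon>0$ below all the positive ones, and so small that $\{\psi\le\epsilon\}$ is compact. Each map $X'_l\to X_l$ is a submersion, so $\psi\circ\pi$ has no critical points in $\{0<\psi\circ\pi\le\epsilon\}$. Hence this set deformation retracts onto $\{\psi\circ\pi=\epsilon\}$.

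Suppose that $\dim X>a$. Then $\dim X>2j$, and by \eqref{dim} a small homotopy moves $\kappa$ off $\pi^{-1}(\Gamma)$. The retraction then moves it into $\{\psi\circ\pi=\epsilon\}$. The hypersurface $\{\psi=\epsilon\}$ is transverse to all the strata and to $\widehat Z$. So it inherits a bounding centre, and its blow-up is $\{\psi\circ\pi=\epsilon\}$. Both hypersurfaces have trivial normal bundles. Replacing $\psi$ by a Nash approximation near this level, we obtain a semialgebraic model of one dimension less.
\vspace{0.2cm}

\noindent{\bf Conclusion}\quad There is a semialgebraic model of dimension $a$.

\subsubsection{Transplanting the model}

For this model choose $\Gamma$ and $\psi$ as above, and let $U=\{\psi\le\epsilon\}$. For small $\epsilon$ it has the homotopy type of $\Gamma$. Since $\dim\Gamma<a$, the bundle $TU$ is isomorphic, and not only stably, to the pull-back of $TX_0$. By the Hirsch--Po\'enaru immersion theorem, the map $U\to X_0$ is homotopic to an immersion. Perturb it so that the strata of $\Gamma$ meet transversally.

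If $a$ is odd, the immersion is now injective on $\Gamma$. If $a=2j$, it has finitely many transverse double points between $j$-dimensional strata. At each of them take a connected sum with $S^j\times S^j$, made at the intersection point of its two factors. The two punctured factors are disjoint framed discs, and they replace the two crossing discs. After decreasing $\epsilon$, we obtain an embedding of $U$ in a manifold $X$ as in the proposition. The homotopy class of the map to $X_0$ is unchanged.

To close up the centre, push the interior of $\widehat Z\cap\partial U$ into an outer collar of $\partial U$ and attach it to $Z\cap U$. After rounding the corner and perturbing outside $U$, we get a closed centre $Z$ in $X$. The blow-up is unchanged over a neighbourhood of $\Gamma$, so (i) and (ii) hold.

It remains to arrange (iii). We may assume $Z\neq\emptyset$ by adding a small framed sphere. Since $\dim(\Gamma\cap Z)\le j-2<\dim Z$, we can add tubes to $Z$ along arcs that avoid $\Gamma$. The $H$-structure extends over a tube by matching an $H$-frame at one end with an $H$-frame at the other, and either component of $H$ may be used. So we can make $Z$ connected and the map
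\[\pi_1Z\longrightarrow\pi_1X\times\pi_0H\]
surjective.

The map $X'\to X$ is an isomorphism on $\pi_1$, and $X\to X_0$ is an isomorphism on $\pi_1$ and $\pi_2$. To compute the kernel on $\pi_2$, pass to universal covers and use $H_2$. We may discard the strata with $l\ge2$, which have codimension at least four in both spaces. The blow-up then replaces a connected submanifold by a $\mathbb{CP}^1$-bundle over it. By the Mayer--Vietoris sequence, the kernel on $H_2$ is generated by the class of a fibre. Some loop has monodromy outside $U(2)$ and so reverses the orientation of the fibre. The class therefore has order at most two. This proves Proposition \ref{centre}.\qed

\subsection{Proof of Theorem \ref{main}}\label{s6}

A {\it thickening} of $K$ is a compact manifold $B$ with a simple homotopy equivalence $K\to B$, such that $\pi_1\partial B\to\pi_1B$ is an isomorphism. For $\dim K\le j$ we use the following theorems of Wall \cite{W1,W2}.
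\begin{enumerate}[(a)]
\item If $j\le a-3$, a $(2j-a+1)$-connected map from $K$ to an $a$-manifold is homotopic to the inclusion of an embedded thickening of codimension zero.
\item Thickenings of $K$ of a given dimension at least $\max(2j+1,6)$ are classified by their stable tangent bundles.
\item A cobordism of dimension at least $6$ that is $2$-connected relative to one end is built on that end from handles of index at least three.
\end{enumerate}

The manifold $W$ is a thickening of a complex $K$ of dimension at most $j$. Let $\alpha\in\pi_2W$ be the element in the hypothesis. Choose a complex line bundle $L$ such that $w_2(W)+c_1(L)$ is odd on $\alpha$. Let $E$ be the sum of $L$ and the real line bundle with first Stiefel--Whitney class $w_1(W)+F^*w_1(X_0)$. Apply Proposition \ref{centre} to $\eta=TW-E$.

Since $w_2(\eta)$ is odd on $\alpha$, the class $\kappa_*\alpha$ is nonzero. It lies in the kernel of $p_*$ by (ii), and generates that kernel by (iii). As $F$ is $2$-connected, so is $\kappa$. By (a), $\kappa$ is realized by a thickening $B\subset X'$. By van Kampen's theorem and excision in the universal cover, the pair $(X'\setminus\operatorname{int}B,\partial B)$ is $2$-connected. So by (c), $X'$ is obtained from $B$ by attaching handles of index at least three.

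Now $X_0$ satisfies \eqref{S} with $u=1$. By Proposition \ref{blow}, $X'$ carries a solution of \eqref{S}, so it is good. Delete the handles in reverse order. Each is a tubular neighbourhood of its cocore, which has codimension at least three. Hence $B$ is good by Proposition \ref{del}, and the boundary of $D(E)\to B$ has positive Ricci curvature by Proposition \ref{close}.

Finally, $D(E)$ and $W$ are thickenings of $K$ of dimension $a+3$, and both have stable tangent bundle $\eta+E$. By (b) they are diffeomorphic.\qed

\appendix

\section{Orientable bundles as transfers of plane bundles}\label{appA}

Segal \cite{Se} and Becker \cite{Be} proved the analogues of the next lemma with $BU(1)$ and $BO(2)$ in place of the Thom space. The classes $\nu-1-\det\nu$ also occur in the induction theorem for orthogonal representations used by Deligne \cite{D}. We include a proof of the form we need.

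\begin{lemma}\label{SB}
Let $K$ be a finite connected complex. Every $\xi\in\widetilde{KO}(K)$ with $w_1(\xi)=0$ is the pull-back of $\delta_0$ under a stable map $K_+\to MO(2)$.
\end{lemma}

\begin{proof}
Let $I(K)\subset KO(K)$ be the subgroup of all such pull-backs. It is natural for stable maps, hence closed under transfers. It contains $\nu-1-\det\nu$ for every plane bundle $\nu$. Its elements have $w_1=0$, because $MO(2)$ is simply connected. It is enough to show that $\xi\in I(K)$ after localizing at each prime $p$.

Write $\xi=V-2k$, where $V$ is oriented of rank $2k$ with frame bundle $\mathcal F$. Let $T\subset SO(2k)$ be a maximal torus, and let $G$ be the preimage in its normalizer of a Sylow $p$-subgroup of the Weyl group. The Euler characteristic of $SO(2k)/G$ is prime to $p$. So the composite of the Becker--Gottlieb transfer \cite{BG} with the projection $\mathcal F/G\to K$ is a $p$-local stable self-equivalence of $K_+$. It therefore suffices to prove the claim on $\mathcal F/G$.

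For representations of a subgroup $G'$ between $T$ and $G$, write $\equiv$ if the associated bundles differ by an element of $I(\mathcal F/G')$. This relation is preserved by induction, which corresponds to the transfer of a finite covering. Since $G$ permutes the $k$ coordinate planes, $\R^{2k}$ is a sum of representations induced from planes $\nu$ of subgroups $G_1\supset T$. We have $\nu\equiv1+\det\nu$. Choose a chain $G_1\subset G_2\subset\dots\subset G$ with each term normal of index $p$ in the next.

If $p$ is odd, then $\det\nu$ is trivial. Inducing the trivial plane by one step gives a sum of $p$ complex characters, each of which is $\equiv\R^2$. Going up the chain, we find that $V\equiv2k$.

If $p=2$, inducing a line by one step gives a plane, which is equivalent to a sum of two lines. So $V$ is equivalent to a sum of lines. Since $\lambda+\lambda'\equiv1+\lambda\otimes\lambda'$, we get $V\equiv(2k-1)+\lambda$ for a single line bundle $\lambda$. Comparing $w_1$ shows that $\lambda$ is trivial.
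\end{proof}

\section{The Bakry--\'Emery dimension of Hitchin spheres}\label{appB}

We prove Proposition \ref{li}. Suppose that $\Ric+\Hess f-\frac1q\,df\otimes df>0$ on $M^n$ with $0<q\le\frac{4(n-1)}{n-2}$. Take the trace, multiply by $\phi^2$ for a smooth function $\phi\not\equiv0$, and integrate by parts:
\[\int\mathrm{Scal}\,\phi^2>\int\Bigl(2\phi\langle d\phi,df\rangle+\frac{\phi^2}q|df|^2\Bigr)\ge-q\int|d\phi|^2 .\]
So the conformal Laplacian $-\frac{4(n-1)}{n-2}\Delta+\mathrm{Scal}$ is positive. Its first eigenfunction gives a conformal metric of positive scalar curvature, contrary to the hypothesis. Hitchin spheres satisfy the hypothesis by \cite{H}.\qed

\begin{thebibliography}{99}
\bibitem{Be} J. C. Becker, Characteristic classes and $K$-theory, Lecture Notes in Math. 428, Springer, 1974.
\bibitem{BG} J. C. Becker and D. H. Gottlieb, The transfer map and fiber bundles, Topology 14 (1975).
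\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, Real Algebraic Geometry, Springer, 1998.
\bibitem{Bu} B. L. Burdick, Ricci-positive metrics on connected sums of products with arbitrarily many spheres, arXiv:1811.11906.
\bibitem{CW} D. Crowley and D. J. Wraith, Positive Ricci curvature on highly connected manifolds, J. Differential Geom. 106 (2017).
\bibitem{D} P. Deligne, Les constantes locales de l'\'equation fonctionnelle de la fonction $L$ d'Artin d'une repr\'esentation orthogonale, Invent. Math. 35 (1976).
\bibitem{DM} L. van den Dries and C. Miller, Geometric categories and o-minimal structures, Duke Math. J. 84 (1996).
\bibitem{GL} M. Gromov and H. B. Lawson, The classification of simply connected manifolds of positive scalar curvature, Ann. of Math. 111 (1980).
\bibitem{H} N. Hitchin, Harmonic spinors, Adv. Math. 14 (1974).
\bibitem{HNW} E. Hupp, A. Naber and K.-H. Wang, Lower Ricci curvature and nonexistence of manifold structure, Geom. Topol. 29 (2025).
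\bibitem{KS} U. Koschorke and B. Sanderson, Self-intersections and higher Hopf invariants, Topology 17 (1978).
\bibitem{L} W.-Q. Li, Positive Bakry--\'Emery Ricci curvature on homotopy spheres, arXiv:2608.24394.
\bibitem{P} G. Perelman, Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers, Comparison Geometry, MSRI Publ. 30 (1997).
\bibitem{R1} P. Reiser, Generalized surgery on Riemannian manifolds of positive Ricci curvature, arXiv:2103.05517.
\bibitem{R2} P. Reiser, Metrics of positive Ricci curvature on simply-connected manifolds of dimension $6k$, J. Topol. 17 (2024).
\bibitem{RT} P. Reiser and F. Tripaldi, Surgery and positive Bakry--\'Emery Ricci curvature, arXiv:2410.18859.
\bibitem{ScY} R. Schoen and S.-T. Yau, On the structure of manifolds with positive scalar curvature, Manuscripta Math. 28 (1979).
\bibitem{Se} G. Segal, The stable homotopy of complex projective space, Quart. J. Math. 24 (1973).
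\bibitem{SY} J.-P. Sha and D.-G. Yang, Positive Ricci curvature on the connected sums of $S^n\times S^m$, J. Differential Geom. 33 (1991).
\bibitem{St} S. Stolz, Simply connected manifolds of positive scalar curvature, Ann. of Math. 136 (1992).
\bibitem{W1} C. T. C. Wall, Classification problems in differential topology IV: Thickenings, Topology 5 (1966).
\bibitem{W2} C. T. C. Wall, Geometrical connectivity I, J. London Math. Soc. 3 (1971).
\bibitem{Wr} D. J. Wraith, Surgery on Ricci positive manifolds, J. Reine Angew. Math. 501 (1998).
\bibitem{Zh} S. Zhou, Examples of Ricci limit spaces with infinite bubbles, arXiv:2611.33884.
\end{thebibliography}

\end{document}
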